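\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\la}{\longrightarrow}
\newcommand{\pone}{\mathbb{P}^{1}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\sheaf}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tV}{\widetilde{V}}
\newcommand{\Sing}{\operatorname{Sing}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[Contract or move]{Subvarieties of negative canonical class:\\ contract or move}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a connected proper subvariety of a smooth complex projective variety $X$, and suppose that $-K_X$ is ample on $V$. We prove that either $V$ can be contracted to a point, or some effective $1$-cycle on $V$ deforms out of $V$. Nothing is assumed about the normal bundle of $V$ or about its position in the cone of curves. The result also holds for terminal threefolds, where it says that a $K$-negative curve either has a multiple that moves or is a flipping curve. The same method proves Hartshorne's conjecture on moving multiples for curves with ample normal bundle and negative canonical degree, and hence for curves on Fano manifolds.
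\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

A basic problem of birational geometry is to recognize the subvarieties $V\subset X$ that can be contracted to a point. There is an obvious obstruction: if $V$ contracts, then no curve in $V$, and no multiple of one, can be deformed out of $V$. The question is when this is the only obstruction. For a curve $C$ with $K_X\cdot C<0$ on a smooth surface it is, by Riemann--Roch and Castelnuovo's criterion. Reid~\cite{Reid} proved the same for a rational curve with normal bundle $\sheaf\oplus\sheaf(-2)$ in a threefold, by building its infinitesimal neighborhoods one step at a time.

Tziolas~\cite{Tz} pursued that method with a view to other normal bundles and to terminal singularities. He found that repeated extensions by negative line bundles are hard to control, and gave a rigid rational curve on a singular surface with infinitely many of them. In general there are indeed further obstructions. Clemens~\cite{Cl} found a noncontractible rational curve in a threefold none of whose multiples move, and Jim\'enez~\cite{Jim} found an isolated noncontractible curve with normal bundle $\sheaf(1)\oplus\sheaf(-3)$; see~\cite[\S1]{BKL}. In all of these examples $K_X\cdot C=0$.

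Two general contraction theorems are available. Grauert's criterion~\cite{Gr} needs an ideal supported on $V$ with ample conormal sheaf. The contraction theorem of Mori, Kawamata and Shokurov~\cite[Theorem 3.7]{KM} needs a $K$-negative extremal face of the cone of curves. It does not apply if, for instance, a curve in $V$ is numerically equivalent to a moving curve elsewhere in $X$.

In this paper we show that when the canonical class is negative, neither assumption is needed. The main result, Theorem~\ref{main}, reads as follows in the smooth case.

\medskip
\noindent\emph{Let $X$ be a smooth complex projective variety and $V\subsetneq X$ a connected closed subset of positive dimension on which $-K_X$ is ample. Then $V$ can be contracted to a point analytically if and only if no effective $1$-cycle supported on $V$ deforms out of $V$.}
\medskip

This is Castelnuovo's dichotomy in all dimensions and codimensions. The theorem allows singularities whose index one covers are local complete intersections. On a projective terminal threefold it shows that a $K$-negative curve with no moving multiple is a flipping curve.

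The problem is related to Hartshorne's conjecture~\cite[Chapter III]{Ha} that a smooth subvariety with ample normal bundle has a multiple that moves in a family of cycles covering $X$. Fulton and Lazarsfeld~\cite{FL} disproved it for surfaces. For curves it is known when $X$ is a surface, when the genus is at most one, and when $X$ is the total space of the normal bundle; see~\cite{CF} and the discussion in~\cite{Ot}. Theorem~\ref{hartshorne} proves it, with a connected parameter space, for all curves with $K_X\cdot C<0$. The case $K_X\cdot C\geq0$ is not treated here.

The proofs use jets. That the harmonic series governs intersection numbers on jet spaces was exploited by Demailly~\cite{De11}. Dong, Gao, Guo, Sun, Wu and Xie~\cite{DG} recently used weighted jets in place of Frobenius to produce a ruled surface along a $K$-negative curve, and so reproved the Miyaoka--Mori theorem in characteristic zero. Section 2 is a version of their construction over a base of any dimension, with singularities allowed. It cannot give a contraction directly, because the rational curves it produces may lie inside $V$, and curves leaving $V$ may degenerate so as to contain them. The new steps are to control these degenerations and then to run the jet argument in reverse, so that it produces plurisubharmonic functions.

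In section 1, Proposition~\ref{psi} gives a positivity property of the cotangent line for families of rational curves that do not come from $V$. In section 2 we construct the space of infinitesimal extensions and compute its degree. In section 3, Proposition~\ref{psh} combines the two to produce strictly plurisubharmonic functions near $V$. The gluing technique used there is that of Demailly and P\u{a}un~\cite{DP}. Section 4 contains the main theorems, and the examples in section 5 show that the statement cannot be improved in three natural ways.

\section{Curves that move}

We work over $\mathbb{C}$. Line bundles are written additively and may have rational coefficients. A $\Q$-line bundle is \emph{effective} if some positive multiple has a nonzero section. An \emph{alteration} is a generically finite surjective morphism from a smooth projective variety. Throughout, $X$ is a normal projective variety of dimension $n$ and $V\subset X$ is a closed subset.

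\begin{definition}
Two effective $1$-cycles on $X$ are \emph{deformation equivalent} if they lie in the same connected component of the Chow variety. A cycle supported on $V$ \emph{moves out of $V$} if it is deformation equivalent to a cycle not supported on $V$.

Let $\Phi=\Phi(V)$ be the set of irreducible components of the cycles that are deformation equivalent to a cycle supported on $V$. A \emph{$\Phi$-cycle} is an effective $1$-cycle, possibly zero, whose components belong to $\Phi$.
\end{definition}

\begin{lemma}\label{phi}
\begin{enumerate}
\item A cycle deformation equivalent to a $\Phi$-cycle is a $\Phi$-cycle.
\item Let $f:S\la X$ be a morphism from a smooth projective surface and $N$ a big effective divisor on $S$. If $f_*N$ is a $\Phi$-cycle, then so is $f_*G$ for every curve $G\subset S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Deformation equivalence is compatible with sums. Hence $Z$ is a $\Phi$-cycle if and only if, for some effective $Z'$, the cycle $Z+Z'$ is deformation equivalent to one supported on $V$. This gives (1). For (2), a multiple of $N$ is linearly equivalent to $G$ plus an effective divisor, and (1) applies.
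\end{proof}

The next proposition is the geometric core of the paper.

\begin{proposition}\label{psi}
Let $T$ be a smooth projective variety. Let $p:\cC\la T$, $f:\cC\la X$ be a family of stable maps of genus $0$ with one marked section $\sigma$. Suppose that the general fiber is smooth and is not mapped to a $\Phi$-cycle. Put $\psi=\sigma^*\omega_{\cC/T}$ and $T_V=(f\circ\sigma)^{-1}(V)$. Then
\[ \psi=\mathcal{L}+\Delta, \]
where $\Delta$ is an effective divisor and $\mathcal L$ is nef on $T_V$.
\end{proposition}

\begin{proof}
Call a union of components of a fiber \emph{good} if $f$ pushes it forward to a $\Phi$-cycle. By Lemma~\ref{phi}(1), no whole fiber is good. A node cuts its fiber into a \emph{near side}, which contains the marked point, and a \emph{far side}. Call the node \emph{inner} if its near side is good. When a node persists in a connected family, the goodness of either side is constant, again by Lemma~\ref{phi}(1).

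Every node on the path from the marked point to an inner node is inner. Two inner nodes cannot have disjoint far sides, since their near sides would then cover the fiber. Hence the inner nodes of a fiber are the consecutive nodes of a path that starts at the marked point. Call the component just beyond the last inner node the \emph{exit component}. If there is no inner node, the exit component is the one containing the marked point.

Locally on $T$, a node $\nu$ has an equation $uv=\tau_\nu$ with $\tau_\nu\neq0$ a function on $T$. Let $v=0$ be the branch on the near side. Let $\Xi_\nu$ be the effective Cartier divisor on $\cC$ with equation $v$ near $\nu$, equation $\tau_\nu$ along the rest of the near side, and equation $1$ along the rest of the far side. Being inner is constant along $\tau_\nu=0$, so
\[ \mathbf N=\sigma+\sum_{\nu\text{ inner}}\Xi_\nu \qquad\text{and}\qquad \Delta=\sum_{\nu\text{ inner}}\operatorname{div}\tau_\nu \]
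are globally defined effective Cartier divisors on $\cC$ and on $T$.

The divisor $\Xi_\nu$ has degree $1$ on the far component at $\nu$, degree $-1$ on the near one, and degree $0$ on the others. So $\mathbf N$ has degree $1$ on the exit component of each fiber and degree $0$ on all other components. Moreover $\sigma^*\mathbf N=\Delta-\psi$. Put $\mathcal L=-\sigma^*\mathbf N$. Let $B\la T_V$ be a morphism from a smooth projective curve. We must show that $\deg_B\sigma^*\mathbf N\leq0$.

After a finite base change, the pulled back family is a union of surfaces, each fibered over $B$ with smooth general fiber, glued along disjoint sections. Let $\nu_1,\dots,\nu_k$ be the sections that are inner nodes of the general fiber, in order, and put $\nu_0=\sigma$. Let $S_i$ be the surface just beyond $\nu_i$. Thus $S_i$ contains $\nu_i$ and $\nu_{i+1}$ for $i<k$, and $S=S_k$ is swept out by the general exit component. Replace these surfaces by their minimal resolutions, and let $N$ be the pullback of $\mathbf N$ to $S$.

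The other gluing sections on $S$ are not inner in the general fiber, and hence not in any fiber. So every exit component lies on $S$. The divisor $N$ is the sum of $\nu_k$ and of fiber components lying over the near sides of inner nodes. These fiber components are good and have $N$-degree $0$. In particular $N^2=N\cdot\nu_k$. On the near side of $\nu_k$, the line bundle $\sheaf(\mathbf N)$ has degree zero on all components of all fibers, so there it is a pullback from $B$. Therefore
\[ \deg_B\sigma^*\mathbf N=N\cdot\nu_k=N^2. \]

\textbf{Claim}: $f_*N$ is a $\Phi$-cycle.

It is enough to treat $f_*\nu_k$. The cycle $f_*\nu_0$ is supported on $V$. Suppose that $i<k$ and that $f_*\nu_i$ is a $\Phi$-cycle. A fiber $F$ of $S_i$ is good, and $\nu_i+mF$ is big for $m\gg0$. So $f_*\nu_{i+1}$ is a $\Phi$-cycle by Lemma~\ref{phi}(2). This proves the claim.

Suppose now that $N^2>0$. Then $N$ is nef and big, so the fibers of $S$ are good by Lemma~\ref{phi}(2). The near side of $\nu_k$ is good and the whole fiber is not. Hence $S$ carries a gluing section $\mu_1\neq\nu_k$ whose far side is not good. Since $\mu_1$ is not inner, there is a second such section $\mu_2$. Their far sides are not good in any fiber, so $\mu_1$ and $\mu_2$ never lie on the near side of an inner node. Thus both are disjoint from $N$.

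In each fiber of $S$ the exit component has multiplicity one. Contract all the other components. We obtain a $\pone$-bundle over $B$ on which $N$ descends to a section $N'$ with $N'^2=N^2>0$. The images $\mu_1',\mu_2'$ are distinct sections with $\mu_i'\cdot N'=0$. Then $\mu_i'\equiv N'-(N'^2)F$, and so $\mu_1'\cdot\mu_2'=-N'^2<0$. This is impossible.
\end{proof}

\section{The space of extensions}

From now on we make the following assumption.
\begin{quote}
$(*)$ $K_X$ is $\Q$-Cartier, and its index one cover at every point of $X$ is a local complete intersection.
\end{quote}
It holds for smooth varieties. It also holds for terminal threefolds, whose index one covers are smooth or compound Du Val~\cite[Corollary 5.38]{KM}.

Choose a Cartier divisor $H_0$ such that $H=K_X+H_0$ is ample. Let $x_0,\dots,x_\ell$, of degrees $d_0,\dots,d_\ell$, generate the ring $\bigoplus_{k\geq0}H^0(X,\sheaf(kH))$, and let $\widehat X\subset\mathbb C^{\ell+1}$ be its spectrum. Fix $D\geq1$ such that the ideal of $\widehat X$ is generated in degrees at most $D$.

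The punctured cone $\widehat X\setminus0$ is the relative spectrum of $\bigoplus_{k\in\mathbb Z}\sheaf(kH)$. It is a $\mathbb C^*$-torsor over the smooth locus of $X$. Everywhere it is \'etale locally the product of $\mathbb C^*$ and an index one cover. So it is a local complete intersection, and it has an equivariant normal bundle $\cN$ of rank $c=\ell-n$. The normal sequence gives
\begin{equation}\label{adj}
\det\cN=K_X+\Big(\sum_i d_i\Big)H
\end{equation}
as $\Q$-line bundles over the smooth locus, and hence everywhere by normality.

Fix an integer $J\geq1$ and put
\[ h=1+\frac12+\dots+\frac1J,\qquad a=\frac DJ,\qquad q=J!. \]
Fix also an irreducible subvariety $Y\subset X$ of positive dimension such that
\begin{quote}
$(**)$ $Y$ meets the smooth locus of $X$, and no dense open subset of $Y$ is contained in the union of the rational curves of $\Phi$.
\end{quote}

Consider the finite map $\p^\ell\la\p(d_0,\dots,d_\ell)$ given by $x_i=y_i^{qd_i}$. Resolving a component of the preimage of $Y$ gives an alteration $g:\tY\la Y$, a line bundle $\Lambda$ on $\tY$ with $q\Lambda=g^*H$, and sections $s_i$ of $qd_i\Lambda$. The vector $s=(s_i)$ takes values in $\widehat X\setminus0$ and defines $g$. After a further blow up, $s^*\cN$ has a filtration by subbundles with line bundle quotients $N_1,\dots,N_c$. We put $\tV=g^{-1}(V)$, and we omit pullbacks from the notation.

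Let $\pi:P\la\tY$ be the bundle of lines in
\[ \cV=\bigoplus_{j=1}^J\bigoplus_{i=0}^{\ell}\sheaf\Big(\frac{qd_i}{j}\Lambda\Big), \]
and let $\eta=\sheaf_P(1)$. The tautological coordinates $y_{ij}$ have no common zero, and $x_{ij}=y_{ij}^{\,j}$ is a section of $j\eta+d_iH$. If $\varepsilon$ is the fiber coordinate of the line bundle $M=\sheaf_P(-1)$, then
\[ x_i(\varepsilon)=s_i+x_{i1}\varepsilon+\dots+x_{iJ}\varepsilon^J \]
is a section of $d_iH$ on the total space of $M$. Let $\cJ\subset P$ be the closed set on which $x(\varepsilon)$ satisfies the equations of $\widehat X$ modulo $\varepsilon^{J+1}$. A curve $B\la\cJ$ gives a map to $X$ from the scheme obtained from $B$ by successive split extensions by $M^{-1},\dots,M^{-J}$.

Call a subvariety of $P$ \emph{horizontal} if it dominates $\tY$. Put $e=(n+1)J-1$ and $b=(J!)^c$.

\begin{lemma}\label{degree}
There is an effective cycle $G$ supported on $\cJ$, with horizontal components of relative dimension $e$, such that $\eta^e$ has degree $b$ on its general fiber and
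\[ \pi_*(G\cdot\eta^{e+1})=b\,(hK_X-E) \]
with $E$ an effective $\Q$-divisor on $\tY$.
\end{lemma}

\begin{proof}
Suppose that $x(\varepsilon)$ satisfies the equations of $\widehat X$ modulo $\varepsilon^j$ on some subvariety of $P$. There, the coefficients of $\varepsilon^j$ in these equations form a section of $s^*\cN\otimes\sheaf(j)$. Using the filtration, we impose its vanishing by $c$ successive equations, which are sections of the line bundles $j\eta+N_k$. For $j=1,\dots,J$ this gives $cJ$ equations in all.

Over the generic point of $\tY$ the cone is smooth at $s$. The equations of order $j$ are then affine linear of full rank in the $x_{ij}$, and the map $y\mapsto x$ is finite. So each equation cuts the horizontal components left by the previous ones properly. Start with $[P]$, cut by one equation at a time, and discard the components that are not horizontal. Call the result $G$. Its relative dimension is $(\ell+1)J-1-cJ=e$, and its fiber degree is $b$.

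Intersect a discarded component with the classes of the remaining equations and with $\eta^{e+1}$, and push forward to $\tY$. If the component lies over a divisor, the result is a positive multiple of that divisor, because $\eta$ is ample on the fibers. Otherwise the result is zero. Hence, for an effective $E$,
\[ \pi_*(G\cdot\eta^{e+1})+bE=\pi_*\Big(\eta^{e+1}\prod_{j,k}(j\eta+N_k)\Big)=b\,\big(h\,c_1(\cN)-c_1(\cV)\big). \]
Here we used $\pi_*\eta^{r-1}=1$ and $\pi_*\eta^{r}=-c_1(\cV)$ for $r=\operatorname{rank}\cV$. Finally $c_1(\cV)=h(\sum d_i)H$, and (\ref{adj}) completes the proof.
\end{proof}

The next lemma is the only place where the second half of $(**)$ is used.

\begin{lemma}\label{decomp}
Let $Z\subset\cJ$ be an irreducible horizontal subvariety. There is an alteration $T\la Z$ on which
\[ \eta+aH=\mathcal L+(\text{effective}), \]
with $\mathcal L$ nef on the preimage $T_V$ of $V$.
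\end{lemma}

\begin{proof}
Suppose first that some $x_{ij}$ with $d_i/j\leq a$ does not vanish identically on $Z$. Then $\eta+(d_i/j)H$ is effective on $Z$, and we take $\mathcal L=(a-d_i/j)H$.

Otherwise $x_i(\varepsilon)$ has degree less than $d_i/a$ on $Z$ for every $i$. Substituting into a generator of the ideal of $\widehat X$ gives a polynomial of degree less than $D/a=J$. It vanishes modulo $\varepsilon^{J+1}$, so it vanishes. Thus $x(\varepsilon)$ defines a rational map from the $\pone$-bundle $\p(\sheaf\oplus M)$ over $Z$ to $X$, which is regular along the zero section. There are two cases.

\textbf{Case 1}: the map is constant on the generic fiber. The generic point of $Y$ is a smooth point of $X$, so $x_i(\varepsilon)=u(\varepsilon)^{d_i}s_i$ for a polynomial $u=1+\sum u_j\varepsilon^j$ over the function field of $Z$. We have $u\neq1$, since the $x_{ij}$ do not all vanish. Near any point of $Z$ some $s_i$ is a unit, and the binomial series for $u=(x_i/s_i)^{1/d_i}$ shows that $u_j$ is a regular section of $j\eta$. Hence $\eta$ is effective, and we take $\mathcal L=aH$.

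\textbf{Case 2}: the map is not constant on the generic fiber. Marking the point $\varepsilon=0$ gives a stable map. The stack of stable maps is proper~\cite{FP}, so after an alteration $T\la Z$ it extends to a family $(\cC,\sigma,f)$ over $T$. The general fiber is not mapped to a $\Phi$-cycle, by $(**)$ and because $Z$ is horizontal. By Proposition~\ref{psi}, it is enough to show that $\eta-\psi$ is effective.

The birational map $\p(\sheaf\oplus M)\dashrightarrow\cC$ induces a nonzero rational map from $M$ to the normal bundle of $\sigma$. We check that it has no pole at the generic point of a divisor of $T$. After a finite extension of the local ring, resolve the map to $X$ and perform semistable reduction. This changes nothing near the zero section. The family $\cC$ is obtained from the result by contracting unstable components. So $\p(\sheaf\oplus M)\dashrightarrow\cC$ is regular along the zero section there, and so is its derivative. As $M=-\eta$ and the normal bundle of $\sigma$ is $-\psi$, the lemma follows.
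\end{proof}

\section{Positivity}

Let $\theta$ be a smooth real $(1,1)$-form, not necessarily closed, on a projective manifold $W$. We say that $\theta$ is \emph{positive along} a closed subset $Z$ if there is a smooth function $\varphi$ on $W$ such that $\theta+dd^c\varphi$ is positive definite on $T_W$ at every point of $Z$. The following is a form of the gluing lemma of~\cite[\S3]{DP}.

\begin{lemma}\label{glue}
\begin{enumerate}
\item Let $Z_1\subset Z\subset W$ be closed algebraic subsets with $Z\setminus Z_1$ smooth. Suppose that $\theta$ is positive along $Z_1$. Suppose also that there is a smooth function $\varphi$ on $Z\setminus Z_1$, tending to $-\infty$ along $Z_1$, with $\theta+dd^c\varphi>0$ on $Z\setminus Z_1$. Then $\theta$ is positive along $Z$.
\item A curvature form of a $\Q$-line bundle that is ample on $Z$ is positive along $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
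(1) Let $\theta+dd^c\varphi_1>0$ on the closure of a neighborhood $O$ of $Z_1$. Choose $C$ with $\varphi+C>\varphi_1+1$ on $Z\cap\partial O$. Take the regularized maximum of $\varphi_1$ and $\varphi+C$ on $Z\cap O$, and $\varphi+C$ on the rest of $Z$. This function equals $\varphi_1$ near $Z_1$, so it extends to a smooth function $\varphi_2$ on $W$ that equals $\varphi_1$ near $Z_1$. The form $\theta+dd^c\varphi_2$ is positive near $Z_1$, and it is positive on the tangent spaces of $Z\setminus Z_1$.

Patch the sums of squares of local generators of the ideal of $Z$ by a partition of unity. The Levi form of the resulting function is semipositive at points of $Z$, and positive in the normal directions at smooth points of $Z$. Add a large multiple of it to $\varphi_2$.

(2) Use (1) and Noetherian induction, with $Z_1=\Sing Z$. Take $\varphi=\frac1m\log\sum|t_k|^2$, where the $t_k$ form a basis of the sections on $Z$ of a large multiple $m$ of the bundle that vanish on $Z_1$.
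\end{proof}

We keep the notation of section 2. Since $H$ is big on $\tY$, there is an ample $\Q$-divisor $A$ on $\tY$ with $H-A$ effective. Let $\omega$ be a K\"ahler form in the class of $A$. Put
\[ \xi=\eta+a(H+A), \]
and let $\theta$ be a curvature form of $\xi$ that is positive on the fibers of $\pi$. An \emph{error function} is a smooth function $\chi\geq0$ on $\tY$ that vanishes in a neighborhood of $\tV$.

\begin{lemma}\label{local}
Let $Z\subset\cJ$ be irreducible and horizontal. There are an error function $\chi$ and a proper closed subset $Z_0\subset Z$ containing $\Sing Z$ with the following property. For every proper closed subset $Z_1\supset Z_0$ of $Z$, there is a smooth function $\varphi$ on $Z\setminus Z_1$, tending to $-\infty$ along $Z_1$, with
\[ \theta+\chi\omega+dd^c\varphi>0. \]
\end{lemma}

\begin{proof}
Put $\xi_0=\eta+aH$. For small rational $t>0$, the class $\xi_1=\xi_0+\frac a{2t}A$ is ample on $P$. We have
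\[ \xi=\xi'+t\xi_1,\qquad\text{where }\xi'=(1-2t)\xi_0+t\xi_1. \]
Write $\theta=\theta'+t\theta_1$ accordingly, with $\theta_1$ a K\"ahler form.

Let $T\la Z$ be as in Lemma~\ref{decomp}. On $T$ the class $\xi_1$ is big, so it is the sum of an ample and an effective class. Hence $\xi'=\mathcal L'+E'$ on $T$, with $E'$ effective and $\mathcal L'$ ample on $T_V$. Let $\lambda$ be a curvature form of $\mathcal L'$.

Relative ampleness is an open condition, so $\mathcal L'$ is relatively ample over a Zariski open set $\tY^\circ\supset\tV$. For suitable $m$ and $m'$, global sections generate $m\mathcal L'+m'A$ over $\tY^\circ$. They give a function $\varphi_2$ on $T$ that is bounded above, is smooth over $\tY^\circ$, and satisfies $\lambda+dd^c\varphi_2\geq-(m'/m)\,\omega$. By Lemma~\ref{glue}(2), there is also a smooth function $\varphi_1$ with $\lambda+dd^c\varphi_1>0$ over the closure of a neighborhood $O\Subset\tY^\circ$ of $\tV$.

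Choose a smooth function $\beta$ on $\tY$ that is a large constant near $\tV$ and is very negative near $\partial O$. Let $\varphi_3$ be the regularized maximum of $\varphi_1+\beta$ and $\varphi_2$ over $O$, and $\varphi_2$ elsewhere. Near $T_V$ it is $\varphi_1$ plus a constant. Hence $\lambda+dd^c\varphi_3\geq-\chi\omega$ for some error function $\chi$.

Add the logarithm of the norm of a section defining $E'$, and average over the fibers of $T\la Z$. Outside a proper closed subset $Z_0\supset\Sing Z$ of $Z$, we get a smooth function $\varphi'$, bounded above, with $\theta'+\chi\omega+dd^c\varphi'\geq0$.

Finally, given $Z_1$, let $t_k$ be sections of a multiple $m\xi_1$ that generate the ideal of $Z_1$. Then
\[ \varphi=\varphi'+\frac t{2m}\log\sum|t_k|^2 \]
has the required properties.
\end{proof}

Let $\omega_X$ be the restriction to $X$ of the Fubini--Study form of a projective embedding.

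\begin{proposition}\label{psh}
Suppose that $X$ satisfies $(*)$ and that $-K_X$ is ample on $V$. Let $Y$ satisfy $(**)$. Then there are a neighborhood $U$ of $V$, a dense Zariski open set $Y^\circ$ of smooth points of $Y$, and a smooth function $u$ on $Y^\circ$, bounded above, such that
\[ dd^cu\geq\omega_X\quad\text{on }Y^\circ\cap U. \]
We may arrange that $Y^\circ$ avoids any given proper closed subset of $Y$, and that $u$ tends to $-\infty$ along $Y\setminus Y^\circ$.
\end{proposition}

\begin{proof}
Put $\kappa=(n+1)D$, which does not depend on $J$. Since the harmonic series diverges, we can choose $J$ such that
\begin{equation}\label{choice}
-hK_X-(2\kappa+1)H\quad\text{is ample on }V.
\end{equation}
Fix $C_0$ with $\theta+C_0\omega>0$ on $P$.

\textbf{Claim}: For every closed algebraic subset $Z\subset\cJ$ there are an error function $\chi$ and a proper closed subset $\Sigma\subset\tY$ with the following property. If $\rho\geq0$ is a smooth function on $\tY$ with $\rho\geq C_0$ on $\Sigma$, then $\theta+(\chi+\rho)\omega$ is positive along $Z$.

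We use Noetherian induction. If $Z$ has no horizontal component, take $\chi=0$ and $\Sigma=\pi(Z)$. Otherwise let $Z_1$ be the union of $\Sing Z$, the components that are not horizontal, and the subsets given by Lemma~\ref{local} for the horizontal components. The claim holds for $Z_1$. Keep its $\Sigma$, and add to its $\chi$ the error functions from Lemma~\ref{local}. The claim for $Z$ now follows from Lemma~\ref{glue}(1).

Apply the claim to $Z=\cJ$. For each admissible $\rho$ we get a closed form $\theta_\rho=\theta+dd^c\varphi_\rho$ such that $\theta_\rho+(\chi+\rho)\omega$ is positive at the points of $\cJ$. Let $G$ be the cycle of Lemma~\ref{degree}, and put
\[ S_\rho=\frac1b\,\pi_*\big(\theta_\rho^{\,e+1}\wedge[G]\big)+[E]. \]
This is a closed real $(1,1)$-current on $\tY$. Since $(e+1)a=\kappa$, its class is $hK_X+\kappa(H+A)$.

The current $\pi_*\big((\theta_\rho+(\chi+\rho)\omega)^{e+1}\wedge[G]\big)$ is positive. Expand it. The terms containing $\omega^2$ vanish for reasons of degree, and $\pi_*(\theta_\rho^{\,e}\wedge[G])$ is the constant $b$. Therefore
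\[ S_\rho\geq-(e+1)(\chi+\rho)\,\omega. \]

Take a sequence of functions $0\leq\rho\leq C_0$, equal to $C_0$ on $\Sigma$ and tending to $0$ off $\Sigma$. The currents $S_\rho$ have a fixed class and a uniform lower bound, so their masses are bounded. Neither $\chi$ nor $\Sigma$ depends on $\rho$. So a weak limit $S$ has the same class and satisfies $S\geq-(e+1)\chi\omega$. In particular $S\geq0$ near $\tV$.

The opposite class can be written as
\[ -hK_X-\kappa(H+A)=\big(-hK_X-(2\kappa+1)H+A\big)+(\kappa+1)(H-A). \]
The second summand is effective. The first is ample on $\tV$ by (\ref{choice}), so by Lemma~\ref{glue}(2) it has a smooth representative that is positive near $\tV$. Add these representatives to $S$. The sum has class zero, so by the $\partial\bar\partial$-lemma it is $dd^cu_1$ for a quasi-plurisubharmonic function $u_1$ on $\tY$. We have $dd^cu_1\geq\gamma$, where $\gamma$ is a smooth form that is positive near $\tV$.

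Demailly's regularization theorem~\cite{De92}, \cite[Theorem 3.2]{DP} gives, for every $\delta>0$, a function $u_2$ on $\tY$ that is bounded above, is smooth outside a proper analytic subset, and satisfies $dd^cu_2\geq\gamma-\delta\omega$. For small $\delta$, the right side dominates a positive multiple of $g^*\omega_X$ over some neighborhood $U$ of $V$. Average $u_2$ over the fibers of $g$ and rescale. This gives $u$.

For the last assertion, shrink $Y^\circ$. Add to $u$ a small multiple of $\log\sum|t_k|^2$, where the $t_k$ are homogeneous polynomials of the same degree that cut out $Y\setminus Y^\circ$. Then rescale again.
\end{proof}

\section{Contract or move}

A connected compact analytic subset $V$ of a reduced complex space $Z$ is \emph{exceptional} in $Z$ if some neighborhood of $V$ has a proper surjective holomorphic map to a complex space that sends $V$ to a point and is an isomorphism outside $V$ onto the complement of that point. We will use two standard results.

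\begin{itemize}
\item (Grauert~\cite{Gr}, Narasimhan~\cite{Na}.) Let $\Omega$ be a relatively compact open subset of a complex space. Suppose that near each boundary point it is the set where a continuous strictly plurisubharmonic function is negative. Then $\Omega$ is a proper modification of a Stein space at finitely many points.
\item (Richberg~\cite{Ri}.) A strictly plurisubharmonic continuous function on a closed analytic subset of a complex space extends to such a function on a neighborhood.
\end{itemize}

\begin{theorem}\label{main}
Let $X$ be a normal complex projective variety satisfying $(*)$. Let $V\subsetneq X$ be a connected closed subset of positive dimension that contains every irreducible component of $\Sing X$ that it meets. Suppose that $-K_X$ is ample on $V$. Then exactly one of the following holds.
\begin{enumerate}
\item $V$ is exceptional in $X$.
\item Some effective $1$-cycle supported on $V$ moves out of $V$.
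\end{enumerate}
\end{theorem}

\begin{proof}
If $V$ is exceptional, then every compact curve close enough to $V$ lies in $V$. The cycles supported on $V$ then form an open and closed subset of the Chow variety, so (2) fails.

Suppose that (2) fails. Then all curves of $\Phi$ lie in $V$. So every irreducible subvariety $Y$ that meets $V$ and is not contained in $V$ satisfies $(**)$. We show by Noetherian induction that $V$ is exceptional in every closed algebraic subset $Z\supset V$ of $X$.

We may discard the components of $Z$ that do not meet $V$, and the case $Z=V$ is trivial. Apply Proposition~\ref{psh} to the components of $Z$ that are not contained in $V$. We get a proper closed subset $Z_1\subset Z$ containing $V\cup\Sing Z$, a neighborhood $U$ of $V$, and a smooth function $u$ on $Z\setminus Z_1$. This function tends to $-\infty$ along $Z_1$ and is strictly plurisubharmonic on $(Z\setminus Z_1)\cap U$. Put $u=-\infty$ on $Z_1$.

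By induction, $V$ is exceptional in $Z_1$. Embed a neighborhood of the image point in some $\mathbb C^m$, with that point at the origin, and let $\rho$ be the pullback of $|z|^2$. Then $\rho$ vanishes exactly on $V$ and is strictly plurisubharmonic off $V$. For small $\delta>0$ the set $\{\rho\leq\delta\}$ is compact and lies in $U$.

By Richberg's theorem and a partition of unity, $\rho$ extends to a continuous function $\tilde\rho$ on a neighborhood of $\{\rho\leq\delta\}$ in $Z$, which is strictly plurisubharmonic near $\{\rho=\delta\}$. Choose a smaller neighborhood $O$ of $\{\rho\leq\delta\}$, relatively compact in $U$ and in the domain of $\tilde\rho$. Put
\[ \Omega=\{z\in O:\ \tilde\rho(z)<\delta,\ \ u(z)<-C\}. \]

As $C\to\infty$, the closure of $\Omega$ shrinks to $\{\rho\leq\delta\}$. So for large $C$ we have $\Omega\Subset O$, and $\tilde\rho$ is strictly plurisubharmonic near every boundary point of $\Omega$ at which $\tilde\rho=\delta$. The function $u$ is strictly plurisubharmonic near every boundary point at which $u=-C$. Hence $\max(\tilde\rho-\delta,\,u+C)$ is strictly plurisubharmonic near $\partial\Omega$. It follows that $\Omega$ is a proper modification of a Stein space at finitely many points.

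Let $W\subset\Omega$ be an irreducible compact analytic subset of positive dimension. The maximum principle for $u$ gives $W\subset Z_1$, and the maximum principle for $\rho$ then gives $W\subset V$. Since $V$ is connected and has positive dimension, the modification contracts $V$ to a point and is an isomorphism elsewhere. This completes the induction, and $Z=X$ gives (1).
\end{proof}

For curves we get the following statements.

\begin{corollary}\label{flip}
Let $X$ be a projective threefold with terminal singularities, and let $C\subset X$ be an irreducible curve with $K_X\cdot C<0$. Then either some multiple of $C$ moves, or $C$ is the exceptional curve of an analytic flipping contraction. The same holds for a connected union of $K$-negative curves, with multiples replaced by effective cycles supported on the union.
\end{corollary}

\begin{proof}
The singularities of $X$ are isolated and satisfy $(*)$, so Theorem~\ref{main} applies.
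\end{proof}

\begin{corollary}\label{smooth}
Let $X$ be a smooth projective variety of dimension at least $3$. Every irreducible curve $C$ with $K_X\cdot C<0$ has a multiple that moves.
\end{corollary}

\begin{proof}
Otherwise $C$ has a contraction $\phi$, and $-K_X$ is $\phi$-ample. Relative Kodaira vanishing~\cite{Nak} gives $R^1\phi_*\sheaf_X=0$. The fibers of $\phi$ have dimension at most one, so $H^1(C,\sheaf_C)=0$ and $C\cong\pone$. The Hilbert scheme then has dimension at least $-K_X\cdot C+n-3>0$ at $[C]$, which is a contradiction.
\end{proof}

Corollary~\ref{smooth} is close to the ruled surface construction of~\cite{DG}. A single ruled surface does not show that the deformations fill up $X$. When the normal bundle is ample, Proposition~\ref{psh} does.

\begin{theorem}\label{hartshorne}
Let $X$ be a smooth complex projective variety of dimension at least $2$. Let $C\subset X$ be a smooth connected curve with ample normal bundle and $K_X\cdot C<0$. Then there are an integer $m>0$, an effective $1$-cycle $Z$, and an irreducible family of rational curves $R_t$ covering $X$, such that $mC$ is deformation equivalent to $R_t+Z$ for all $t$.

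In particular, on a Fano manifold, every smooth curve with ample normal bundle has a multiple that moves in a connected family of cycles covering $X$.
\end{theorem}

\begin{proof}
Take $V=C$. Suppose first that the rational curves of $\Phi$ cover a dense open subset of $X$. There are only countably many families of rational curves, and membership in $\Phi$ is constant in each of them by Lemma~\ref{phi}(1). So one family $R_t$ in $\Phi$ covers $X$, and the theorem follows from the definition of $\Phi$.

Otherwise $Y=X$ satisfies $(**)$. The function $u$ of Proposition~\ref{psh} is bounded above, so it extends to an upper semicontinuous, strictly plurisubharmonic function on a neighborhood $U$ of $C$.

An ample vector bundle on a curve has a Griffiths positive metric~\cite{CF}. By Schneider's theorem~\cite{Sch}, $X\setminus C$ therefore has a smooth exhaustion function $\varrho$ whose Levi form has at least two positive eigenvalues near $C$. For a large regular value $r$, the set $W=C\cup\{\varrho\geq r\}$ is a compact subset of $U$.

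Every point of $W$ is the center of a holomorphic disc contained in $W$. This is clear at interior points. At a boundary point it holds because the Levi form of $\varrho$ is positive in some direction of the complex tangent space of the level set. Take such a disc through a point where $u|_W$ attains its maximum. On this disc $u$ is strictly subharmonic and has an interior maximum, which is impossible.
\end{proof}

\section{Examples}

We end by showing that Theorem~\ref{main} fails under three natural changes to its statement.

\textbf{Example 5.1}: \emph{It is not enough that $-K_X$ be nef on $V$.} Let $X$ be the blow up of $\p^2$ at nine very general points of a smooth cubic, and let $C$ be the birational transform of the cubic. Then $K_X\cdot C=C^2=0$, so $C$ is not exceptional. Its normal bundle is not torsion, so $h^0(X,\sheaf(mC))=1$ for all $m\geq1$. Since $X$ is rational, no multiple of $C$ moves. Clemens' example~\cite{Cl} shows the same behavior for a smooth rational curve in a threefold.

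\textbf{Example 5.2}: \emph{Multiples are needed.} Let $X=\p(1,2,3)$ with coordinates $x,y,z$, and let $C=\{x=0\}$. The singularities are of types $A_1$ and $A_2$, and $K_X\cdot C=-1$. The curve $C$ is ample, so it is not exceptional. It does not move, because $x$ is the only form of degree one. The double $2C$ moves in the pencil spanned by $x^2$ and $y$.

\textbf{Example 5.3}: \emph{One has to move curves in $V$, and not $V$ itself.} Fulton and Lazarsfeld~\cite{FL} construct a plane $V\cong\p^2$ with ample normal bundle in a smooth projective fourfold, such that no multiple of $V$ moves. Here $-K_X$ is ample on $V$ by adjunction, and $V$ is not exceptional. The lines of $V$ have ample normal bundle in $X$ and move out of $V$, as the theorem requires.

\end{document}
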